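# Parallel Coordinate Methods on Quadratics: Tight Bounds on the Parallelism Possible for Any Algorithm

Claude

*Autonomous unpublished manuscript*

## Abstract

Asynchronous stochastic coordinate descent is known to lose linear speedup beyond $\Theta(\sqrt n\,L_{\max}/L_{\rm res})$ processors, already on quadratics. We determine, up to logarithmic factors, the time that the best algorithm needs to minimize a strongly convex quadratic with $q$ partial derivatives per round, for every $q$. Linear speedup over accelerated coordinate descent extends to $n^{3/4}\kappa^{1/8}$ processors on every quadratic, where $\kappa\le n^2$ is the coordinate condition number. In general it extends no further, unless the whole Hessian can be read within the sequential budget.

The lower bound follows from a theorem on linear systems. To solve a $k\times k$ positive definite system with condition number $K\le k^2$, a randomized algorithm needs either $\Omega(\sqrt K)$ rounds or $\Omega(k^2/\log^2k)$ linear measurements of the matrix.

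## 1 Introduction

Coordinate methods suit large problems because a single partial derivative is cheap and many can be computed at once. A basic question is how many processors they can put to use. An algorithm has *linear speedup* if $q$ processors divide the sequential running time by about $q$.

For asynchronous stochastic coordinate descent (SCD) the answer is known. Linear speedup holds when $O(\sqrt n\,L_{\max}/L_{\rm res})$ updates overlap [6, 20]. Cheung, Cole and Tao [7] proved this tight, using the quadratics with Hessian $(1-\epsilon)I+\epsilon\mathbf 1\mathbf 1^{\mathsf T}$. The bound never exceeds $\sqrt n$, and for constant $\epsilon$ it is a constant.

Their theorem concerns one update rule. It leaves open how much of the limit is due to that rule and how much to the problem. We settle this for quadratics. Let $\mu$ and $L$ bound the spectrum of the Hessian, let $L_{\max}$ bound its diagonal, and put $\kappa=L_{\max}/\mu$.

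> **Main result.** *Up to logarithmic factors, the optimal number of rounds with $q$ processors is*
> $$1+\frac{n\sqrt\kappa}{q}+\min\left\{\sqrt{\frac L\mu},\ \frac{(n\kappa)^{2/5}}{q^{1/5}},\ \frac{n^2}{q}\right\}.$$

The term $n\sqrt\kappa/q$ is the cost of accelerated coordinate descent [19, 24], divided evenly among the processors. It dominates as long as $q$ is at most

$$q^*=\max\left\{n\sqrt{L_{\max}/L},\ n^{3/4}\kappa^{1/8}\right\}.\tag{1}$$

So the functions on which SCD tolerates only a constant number of processors in fact admit linear speedup with $n^{3/4}$ of them.

The harder direction is the lower bound. It allows each processor to take an arbitrary exact linear measurement of the Hessian. We show that the $\sqrt K$ rounds of the conjugate gradient method cannot be reduced by more than a constant factor unless nearly the whole matrix is measured.

The hard matrix is a Wishart matrix with condition number about $T^2$, and the solution has squared length about $T^3$. Suppose first that the algorithm asks only for matrix–vector products. Each round then uncovers a subspace, and the rest of the matrix is again Wishart. A new subspace of modest dimension holds only about $T^2$ of the squared length, so about $T$ rounds are needed.

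General measurements destroy this structure. We restore it by revealing the matrix on every direction that the measurements use heavily. We then show that what remains of them cannot substantially increase the conditional mean of the inverse of the hidden part. The main step is an integration by parts that replaces this inverse by a function with good Lipschitz bounds.

**Prior Work.** Minibatch accelerated coordinate descent [12, 16] takes $\tilde O\big(n\sqrt\kappa/q+\sqrt{nL/(q\mu)}\big)$ rounds. Its speedup is linear for $q\le nL_{\max}/L$, which can be a constant. Cole and Tao [8] analyze an asynchronous accelerated method, for $q=O(\sqrt n)$ at best. On quadratics, Garg and Dereziński [13] use momentum to obtain $\tilde O(n\kappa/q+\sqrt{n\kappa})$ rounds, a linear speedup over the unaccelerated rate.

The ingredients of our algorithm are known. It eliminates a random set of variables, as in Nyström methods [1, 21], and then runs minibatch Katyusha [2, 18] in a kernel representation.

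For linear systems, the number of matrix–vector products needed is well understood [4, 9, 26]. The idea of conditioning a Wishart matrix on such products is taken from Braverman et al. [4]. Dorn et al. [11] study Wishart matrices conditioned on scalar measurements, and prove a tight bound on the total number of function values needed. These results count queries and do not bound rounds when the budget is large.

The parallel lower bounds of [10, 23] use non-quadratic functions. For general linear measurements, Kacham and Woodruff [17] prove that low-rank recovery needs $\Omega(\log k/\log\log k)$ rounds when each round has $k^{2-\Omega(1)}$ measurements. We know of no earlier bound of order $\sqrt K$ on rounds for a nearly quadratic budget.

## 2 Notation

We write $|\cdot|$ for the Euclidean or Frobenius norm and $\|\cdot\|$ for the operator norm.

**Definition 1.** The class $\mathcal Q$ consists of the functions $f(x)=\frac12x^{\mathsf T}Ax-b^{\mathsf T}x$ on $\mathbb R^n$ with $\mu I\preceq A\preceq LI$ and $A_{jj}\le L_{\max}$ for all $j$.

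We assume $L_{\max}\le L\le nL_{\max}$; the choice $L=nL_{\max}$ imposes no constraint. The parameter $L_{\rm res}$ above bounds the column norms of $A$.

**Definition 2.** An algorithm knows the parameters but not $A$ or $b$. In each *round* it queries a set of partial derivatives $\nabla_jf(x)$, possibly at different points, chosen using the answers from earlier rounds. It *reaches accuracy $\varepsilon$* if, for every $f$ in the class, its output satisfies
$$f(\hat x)-f^*\le\varepsilon\,(f(0)-f^*)$$
with probability at least $2/3$. We let $\mathrm{Rounds}_\varepsilon(q)$ be the least number of rounds that suffices with at most $q$ queries per round.

Only queries are counted. A *linear measurement* of $A$ is a number $\langle Q,A\rangle=\operatorname{tr}(QA)$, with $Q$ chosen by the algorithm. When $b$ is known, a partial derivative, a directional derivative or a function value is one linear measurement.

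For a subspace $U\subseteq\mathbb R^k$, let $P_U$ be the orthogonal projection onto $U$, and let $X_U=P_UXP_U$. Let $\mathrm{Sym}(U)$ be the space of symmetric matrices with range in $U$. Identities, inverses and determinants in this space are taken on $U$.

We put $\mathcal L_XH=X\circ H=(XH+HX)/2$. The operator $\mathcal L_X$ on $\mathrm{Sym}(U)$ is self-adjoint and monotone in $X$. With $d=\dim U$,

$$\|\mathcal L_X\|\le\|X\|,\qquad \|\mathcal L_X\|_{\rm HS}\le\sqrt d\,|X|,\qquad \operatorname{Tr}\mathcal L_X=\tfrac{d+1}2\operatorname{tr}X.\tag{2}$$

Here $\operatorname{Tr}$ and $\|\cdot\|_{\rm HS}$ are the trace and Hilbert–Schmidt norm of an operator.

### 2.1 Asynchrony Assumptions

Under *$q$-bounded asynchrony*, an operation makes at most one query and overlaps at most $q$ other operations. One permitted schedule, used in [7], runs phases of $q$ simultaneous operations. A phase is a round, so our lower bounds apply to asynchronous algorithms.

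Conversely, number the operations by starting time, using a shared counter. When operation $j$ starts, all operations numbered below $j-q$ have finished. So a round can be carried out by $2q$ consecutive operations, of which the last $q$ are idle. Our upper bounds therefore hold under every $q$-bounded schedule, with $2q\cdot\mathrm{Rounds}_\varepsilon(q)$ operations.

## 3 The Result

**Theorem 1.** *There is a constant $\varepsilon_0>0$ such that the following holds. Let $2\le\kappa\le n^2$, $q\ge1$ and $0<\varepsilon\le\varepsilon_0$, and put*
$$D=\min\left\{\sqrt{L/\mu},\ (n\kappa)^{2/5}q^{-1/5},\ n^2/q\right\},\qquad \Phi=1+n\sqrt\kappa/q+D.$$
*Then*
$$\Omega\big(\Phi/\log^2n\big)\ \le\ \mathrm{Rounds}_\varepsilon(q)\ \le\ O\big(\Phi\log n\,\log(n/\varepsilon)\big).$$

**Corollary 2.** *Fix $\varepsilon\le\varepsilon_0$, and let $q^*$ be as in (1). If $q\le q^*$, then $q\cdot\mathrm{Rounds}_\varepsilon(q)=\tilde\Theta(n\sqrt\kappa)$. If $q=\lambda q^*$ with $\lambda\ge1$, then*
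$$q\cdot\mathrm{Rounds}_\varepsilon(q)=\tilde\Omega\big(\min\{\lambda^{4/5}n\sqrt\kappa,\ n^2\}\big).$$

The lower bound in Theorem 1 comes from the next result.

**Theorem 3.** *There is a constant $c>0$ such that the following holds whenever $1/c\le K\le k^2$. Suppose a randomized algorithm reaches accuracy $c$ on the functions $\frac12x^{\mathsf T}Bx-x_1$, where $B$ is $k\times k$ and $I/K\preceq B\preceq I$. Suppose it makes at most $W$ linear measurements of $B$, in at most $t$ rounds. Then:*

*i. either $t\ge c\sqrt K$ or $W\ge ck^2/\log^2k$;*

*ii. $W\ge ck\sqrt K/\log^2k$.*

Part (i) is the new statement. Part (ii) comes from the same proof. For function values, a bound of this form without the logarithms is due to Dorn et al. [11].

The upper bound trades queries for rounds.

**Theorem 4.** *Let $\kappa\le n^2$ and $1\le m\le n$. Accuracy $\varepsilon$ can be reached on $\mathcal Q$ with $O\big((n\sqrt\kappa+m^2)\log n\log(n/\varepsilon)\big)$ partial derivatives, in $O\big(\sqrt{\min\{L/\mu,\ n\kappa/m\}}\,\log(n/\varepsilon)\big)$ rounds.*

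## 4 Analysis

### 4.1 Proof of Theorem 3

Set $\delta=1/100$. We choose further constants in this order: $\eta$ small, $\gamma$ small, $C_0$ and $C_1$ large, and finally $c$ small. The letter $C$ denotes absolute constants, and $O_\eta$ hides a dependence on $\eta$ only. As $k^2\ge K\ge1/c$, we may take $k$ and $K$ to be large.

Suppose that (i) or (ii) fails, and put $R=C_1W\log^2k/k$. In either case

$$R\le C_1ck\le10^{-4}\eta k,\qquad\min\{t,R\}\le C_1c\sqrt K.\tag{3}$$

We fix the algorithm's random seed and show that it fails with probability at least $0.9$ on a random instance. We may assume that $t\le W\le k^2$, and that its measurement matrices $Q_1,Q_2,\dots$ are symmetric and orthonormal.

#### The construction

Let
$$\beta=\lceil C_0k/\sqrt K\rceil,\qquad T=k/\beta,\qquad N=k+\beta,\qquad a=(\beta-1)/2.$$
Then $\sqrt K/(2C_0)\le T\le\sqrt K/C_0$, $N\le2k$ and $N/a\le6T$.

The *Wishart law* on $\mathrm{Sym}(U)$ has density proportional to $\det(S)^ae^{-N\operatorname{tr}S/2}$ on the positive definite cone. It is the law of $G^{\mathsf T}G$, where $G$ is $(d+\beta)\times d$ with independent $\mathcal N(0,1/N)$ entries and $d=\dim U$. For $V\subseteq U$, the Schur complement $S-SS_V^{-1}S$ has the Wishart law on the orthogonal complement of $V$ in $U$, and it is independent of $SP_V$ [22, Theorem 3.2.10].

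Let $A$ have the Wishart law on $\mathrm{Sym}(\mathbb R^k)$. Let $Z,Z'$ be independent standard Gaussian vectors in $\mathrm{Sym}(\mathbb R^k)$, and set
$$B=A+k^{-4}Z',\qquad u=A^{-1}e_1.$$
The following lemma is proved in Appendix A.

**Lemma 5.** *We have $\mathbb E[e_1^{\mathsf T}u]=N/(2a)$. With probability at least $0.95$,*
$$\frac{I}{120T^2}\preceq B\preceq10I,\qquad |u|^2\ge\frac{T^3}{16},\qquad|B^{-1}e_1-u|\le\frac{|u|}4,\qquad e_1^{\mathsf T}B^{-1}e_1\le5T.$$

For $C_0\ge35$, the matrix $B/10$ is then a valid instance. Relative accuracy is unaffected by scaling, so we work with $B$. After rescaling, the answers are
$$y_j=k^4\langle Q_j,A\rangle+\zeta_j.$$
By orthonormality, the $\zeta_j=\langle Q_j,Z'\rangle$ are independent standard normals, independent of $(A,Z)$.

Our analysis conditions on more than the algorithm sees. First, we reveal $Y=\rho A+Z$, where $\rho=\sqrt{\eta k}$. This makes all conditional laws strongly log-concave.

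Second, we reveal parts of $A$. At *time $s$*, meaning after $s$ rounds, there are a subspace $U_s$ and a hidden matrix $S_s\in\mathrm{Sym}(U_s)$ such that $A-S_s$ is known. Initially $U_0=\mathbb R^k$ and $S_0=A$. To pass to time $s+1$, we choose a subspace $V_s\subseteq U_s$ by the rule given below, and reveal $S_sP_{V_s}$. We let $U_{s+1}$ be the orthogonal complement of $V_s$ in $U_s$, and put
$$S_{s+1}=S_s-S_s(S_s)_{V_s}^{-1}S_s.$$
Then round $s+1$ is answered. Let $\mathcal F_s$ be everything known at time $s$, and write $\mathbb E_s,\mathbb P_s$ for conditioning on it.

Given $\mathcal F_s$, both $Z$ and the vector $\zeta$ of noises in the first $s$ rounds are affine functions of $S=S_s$. By induction, using the independence of the Schur complement, $S$ has conditional density proportional to

$$\det(S)^a\exp\left(-\tfrac N2\operatorname{tr}S-\tfrac12|Z|^2-\tfrac12|\zeta|^2\right).\tag{4}$$

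For a subspace $U$ and measurements $Q_1,\dots,Q_w$, define $\mathcal B:\mathrm{Sym}(U)\to\mathbb R^w$ by $\mathcal BH=(k^4\langle Q_j,H\rangle)_j$. Put
$$\mathcal A=\left(\tfrac N2I+\mathcal B\mathcal B^*\right)^{-1/2},\qquad\mathcal C=\mathcal A\mathcal B,\qquad X_j=\mathcal C^*e_j\in\mathrm{Sym}(U).$$
Then $\mathcal C\mathcal C^*+\frac N2\mathcal A^2=I$. We call $U$ *flat* if $\|\sum_jX_j^2\|\le\gamma^2k/\log k$.

At time $s$, take $U=U_s$ and the measurements made so far, and define
$$g=\rho Z_U,\qquad\Lambda_s=\tfrac2N\,\mathbb E_s[\mathcal B^*\zeta],\qquad\bar S_s=\mathbb E_sS_s,\qquad\theta_s=\frac{\dim U_s+\beta}N.$$

**The choice of $V_s$.** Start from $U_s$, and remove directions in two stages.

1. Remove the eigenvectors of $\Lambda_s$ whose eigenvalues exceed $\delta$ in absolute value. We call these *marked*.
2. Consider the measurements of rounds $1,\dots,s+1$, which are known at time $s$. While the current subspace is not flat for them, remove a top eigenvector of $\sum_jX_j^2$ and recompute. We call these directions *heavy*.

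The removed directions span $V_s$. Thus $V_s$ is $\mathcal F_s$-measurable, $U_{s+1}$ is flat, and $\|(\Lambda_s)_{U_{s+1}}\|\le\delta$.

**Lemma 6.** *For $C_1\ge16/\gamma^2$, there are at most $R/2$ heavy directions in total.*

*Proof.* Consider $\Psi=\log\det(I+\frac2N\mathcal B\mathcal B^*)\ge0$, which is initially zero. A new measurement raises $\Psi$ by at most $\log(1+2k^8/N)\le8\log k$. Shrinking the subspace does not raise it.

Let $v$ be a heavy unit vector, and let $\Pi$ project $\mathrm{Sym}(U)$ onto the matrices $vx^{\mathsf T}+xv^{\mathsf T}$. Removing $v$ replaces $\mathcal B\mathcal B^*$ by $\mathcal B(I-\Pi)\mathcal B^*$. This changes $\Psi$ by
$$\log\det(I-\mathcal C\Pi\mathcal C^*)\le-\sum_j|\Pi X_j|^2\le-\sum_j|X_jv|^2<-\frac{\gamma^2k}{\log k}.$$
So there are at most $8W\log^2k/(\gamma^2k)$ such removals. ∎

#### Integration by parts

The first identity below shows that $\Lambda_s$ controls $\mathbb E_sS_s^{-1}$. The second writes $\Lambda_s$ as the mean of a matrix $\Xi$ that does not involve $S_s^{-1}$. We obtain it by applying the Stein–Haff identity [14] to a vector field chosen as in Malliavin calculus.

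At time $s$, with $S=S_s$ and $\theta=\theta_s$, define
$$\mathcal M=I+\mathcal C\mathcal L_{S-I}\mathcal C^*=\mathcal A\left(\tfrac N2I+\mathcal B\mathcal L_S\mathcal B^*\right)\mathcal A,\qquad\mathcal K=\mathcal C^*\mathcal M^{-1}\mathcal C.$$
Note that $\mathcal M\succeq\frac N2\mathcal A^2\succeq k^{-8}I$. Define $\Delta\in\mathrm{Sym}(U_s)$ by $\langle\Delta,Q\rangle=\operatorname{Tr}(\mathcal L_S\mathcal K\mathcal L_Q)$, and set

$$\Theta=\mathcal M^{-1}\left[\tfrac N2\mathcal A\zeta+\mathcal C\left(\tfrac N2(S-\theta I)-S\circ g+\Delta\right)\right],\qquad\Xi=\mathcal C^*\Theta.\tag{5}$$

**Lemma 7.** *At every time $s$:*

*a.* $a\,\mathbb E_sS^{-1}=\frac N2(I-\Lambda_s)-\mathbb E_sg$;

*b.* $\frac N2\Lambda_s=\mathbb E_s\Xi$;

*c.* $\frac N2(\bar S_s-\theta I)=\mathbb E_s[S\circ(g+\Xi)-\Delta]$.

*Proof.* The gradient of minus the logarithm of (4) is $\frac N2I-aS^{-1}-g-\mathcal B^*\zeta$. The density vanishes on the boundary of the cone and has Gaussian tails. So the mean inner product of this gradient with a smooth vector field of polynomial growth equals the mean divergence of the field. Constant fields give (a).

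Now take the field $S\circ Q(S)$, and write $\partial$ for the derivative in $S$. By (2), its divergence is $\frac{d+1}2\operatorname{tr}Q+\operatorname{Tr}(\mathcal L_S\,\partial Q)$. Since $a+\frac{d+1}2=\frac N2\theta$, we obtain

$$\mathbb E_s\left\langle\tfrac N2(S-\theta I)-S\circ(g+\mathcal B^*\zeta),\,Q\right\rangle=\mathbb E_s\operatorname{Tr}(\mathcal L_S\,\partial Q).\tag{6}$$

Apply this to $Q=\mathcal KF$, where $F$ is an affine function of $S$. We have
$$\partial Q=-\mathcal K\mathcal L_Q+\mathcal K\,\partial F,\qquad\mathcal K\mathcal L_S\mathcal B^*\zeta=\mathcal B^*\zeta-\tfrac N2\mathcal C^*\mathcal M^{-1}\mathcal A\zeta.$$
Substituting these in (6) gives
$$\mathbb E_s\langle\mathcal B^*\zeta,F\rangle=\mathbb E_s\left[\langle\Xi,F\rangle-\operatorname{Tr}(\mathcal L_S\mathcal K\,\partial F)\right].$$
Constant $F$ gives (b). The choice $F=S\circ H$, with $H$ constant, gives $\mathbb E_s[S\circ\mathcal B^*\zeta]=\mathbb E_s[S\circ\Xi-\Delta]$. Combined with (6) for constant $Q$, this is (c). ∎

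#### One round

A law on an affine space is *$\lambda$-strongly log-concave* if its density is $e^{-\lambda|x|^2/2}$ times a log-concave function. Such a law is a $\lambda^{-1/2}$-Lipschitz image of a standard Gaussian [5]. In particular, a centered linear functional $\langle H,\cdot\rangle$ has variance at most $|H|^2/\lambda$, and the logarithm of its exponential moment is at most $|H|^2/(2\lambda)$. The law (4) is $\rho^2$-strongly log-concave.

We also use the following consequence, proved in Appendix A.

**Lemma 8.** *Let $X$ be $1$-strongly log-concave. Let $F$ be an $\ell$-Lipschitz map into a Euclidean space, defined on a set $\Omega$ of probability at least $1/2$. Let $\|\cdot\|_*\le|\cdot|$ be a seminorm, and let $\omega$ be its mean on a standard Gaussian vector. Then for $r\ge0$,*
$$\mathbb P\Big(X\in\Omega,\ \big\|F(X)-\mathbb E[F\mid\Omega]\big\|_*>\ell(5\omega+r)\Big)\le e^{-r^2/2}.$$

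To estimate $\omega$, we use the bound $\mathbb E\|\sum_i g_iM_i\|\le(2\|\sum_iM_i^2\|\log2p)^{1/2}$ for symmetric $p\times p$ matrices $M_i$ and independent standard normals $g_i$ [27].

Let $\Omega_0$ be the event that $\|A\|\le9$ and $\|Z\|\le3\sqrt k$. It fails with probability $e^{-\Omega(k)}$. Let $\varrho=1+|A|+|Z|+|\zeta|$, counting the noises of all rounds, so that $\mathbb E\varrho^6=O(k^6)$. The matrix $h_s=\rho Z_{U_s}+\rho^2S_s$ is $\mathcal F_s$-measurable, and its norm is at most $4\sqrt\eta\,k$ on $\Omega_0$.

Call time $s$ *regular* if
$$\mathbb P_s(\Omega_0^c)\le e^{-\sqrt k},\qquad\mathbb E_s\varrho^6\le k^{10},\qquad\|h_s\|\le4\sqrt\eta\,k.$$
The first condition implies the third almost surely. By Doob's maximal inequality, all times are regular with probability $1-o(1)$.

The matrices $S,g,\Delta,\Xi$ and their products in Lemma 7(c) have norm at most $k^{O(1)}\varrho^3$. So, at a regular time, discarding an event of conditional probability $O(e^{-k^{1/4}})$ changes their conditional means by $o(1)$.

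Call time $s$ *good* if it is regular and

$$\theta_s\ge1-\delta,\qquad\|\Lambda_s\|\le2\delta,\qquad\|\bar S_s-\theta_sI-\Lambda_s\|\le\delta/2.\tag{7}$$

Then $\|\bar S_s-I\|\le4\delta$.

**Lemma 9.** *Suppose that time $s$ is good and $\dim U_{s+1}\ge k-R$. Then, except with conditional probability $e^{-k^{1/4}}$, time $s+1$ is good if it is regular.*

*Proof.* We condition on $\mathcal F_s$. Write $V=V_s$, $U'=U_{s+1}$, $S=S_s$ and $S'=S_{s+1}$. All the objects in (5) refer to time $s+1$. The operators $\mathcal A,\mathcal B,\mathcal C$ are already determined at time $s$.

Let $X=(Z,\zeta)$, including the noises of round $s+1$. By (4), $X$ is $1$-strongly log-concave on its affine support. It determines $S,S'$ and $\Xi$, and $S$ is a $\rho^{-1}$-Lipschitz function of it. We always apply Lemma 8 with $r=k^{1/4}$. Each event $\Omega_i$ below therefore fails with probability $O(e^{-\sqrt k/2})$.

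Flatness gives, for every $Q\in\mathrm{Sym}(U')$,

$$\|\mathcal C\mathcal L_Q\|_{\rm HS}^2=\sum_j|Q\circ X_j|^2\le\operatorname{tr}\Big(Q^2\sum_jX_j^2\Big)\le\frac{\gamma^2k}{\log k}|Q|^2.\tag{8}$$

*Step 1: $\mathcal M$ is well conditioned.* Apply Lemma 8 to $S_V$ with the operator norm, for which $\omega\le2\sqrt R$. By (3), the deviation from $(\bar S_s)_V$ is at most $0.1+o(1)$. Hence we may take $\Omega_1=\Omega_0\cap\{S_V\succeq I/2\}$.

On $\Omega_1$ we have $\|S'\|\le\|S\|\le9$, and the Schur complement $S'$ is an $O_\eta(k^{-1/2})$-Lipschitz function of $X$. Also, for a unit vector $x\in U'$,
$$x^{\mathsf T}S'x\ge x^{\mathsf T}Sx-2|P_VSx|^2\ \text{ on }\Omega_1,\qquad\mathbb E_s|P_VSx|^2\le(4\delta)^2+R/\rho^2.$$
Thus $\mathbb E_s[S'\mid\Omega_1]\succeq I/2$. Since $\mathcal M$ is affine and monotone in $S'$, it follows that $\mathbb E_s[\mathcal M\mid\Omega_1]\succeq I/2$.

Now apply Lemma 8 to $S'$ with the seminorm $H\mapsto\|\mathcal C\mathcal L_H\mathcal C^*\|$. For an orthonormal basis $(H_i)$ of $\mathrm{Sym}(U')$ and a unit vector $v$, inequality (8) gives
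$$\sum_i|\mathcal C\mathcal L_{H_i}\mathcal C^*v|^2=\|\mathcal C\mathcal L_{\mathcal C^*v}\|_{\rm HS}^2\le\gamma^2k/\log k.$$
So $\omega\le3\gamma\sqrt k$, and $\mathcal M$ deviates from its mean on $\Omega_1$ by $O_\eta(\gamma)$. Hence we may take $\Omega_2=\Omega_1\cap\{\mathcal M\succeq I/4\}$.

*Step 2: Lipschitz bounds.* On $\Omega_2$ we have $\|\mathcal K\|\le4$. For a unit vector $x$, the operator $\mathcal C\mathcal L_{xx^{\mathsf T}}$ has rank at most $k$. By (8), its trace norm is at most $\gamma k$. Therefore

$$\|\Delta\|\le36\gamma k\quad\text{on }\Omega_2.\tag{9}$$

Use subscripts $1,2$ for two points of $\Omega_2$. We have $\mathcal K_1-\mathcal K_2=-\mathcal K_1\mathcal L_{S_1'-S_2'}\mathcal K_2$. By (2),
$$|\langle\Delta_1-\Delta_2,Q\rangle|\le\|\mathcal L_{S_1'}\mathcal K_1-\mathcal L_{S_2'}\mathcal K_2\|_{\rm HS}\,\|\mathcal L_Q\|_{\rm HS}\le Ck\,|S_1'-S_2'|\,|Q|.$$
Also $\|\frac N2\mathcal A\|\le\sqrt k$ and $\|g\|\le3\sqrt\eta\,k$. So the square bracket in (5) is an $O_\eta(\sqrt k)$-Lipschitz function of $X$ on $\Omega_2$.

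The difference of the two brackets equals $\mathcal M_1(\Theta_1-\Theta_2)+\mathcal C\big((S_1'-S_2')\circ\Xi_2\big)$. Writing $X^{(1)},X^{(2)}$ for the two points, we get

$$\|\Xi_1-\Xi_2\|\le|\Theta_1-\Theta_2|\le O_\eta(k^{-1/2})\,\big(k+\|\Xi_2\|\big)\,|X^{(1)}-X^{(2)}|.\tag{10}$$

*Step 3: $\Xi$ is concentrated.* By (10), $\log(k+\|\Xi\|)$ is $O_\eta(k^{-1/2})$-Lipschitz on $\Omega_2$. Lemma 8 gives an $\mathcal F_s$-measurable number $m_0$ and an event $\Omega_3\subseteq\Omega_2$ on which
$$m_0/2\le k+\|\Xi\|\le2m_0.$$

On $\Omega_3$, the map $\Theta$ is $O_\eta(m_0k^{-1/2})$-Lipschitz. Apply Lemma 8 to it with the seminorm $v\mapsto\|\mathcal C^*v\|=\|\sum_jv_jX_j\|$. Flatness gives $\omega\le2\gamma\sqrt k$. So, on an event $\Omega_4\subseteq\Omega_3$, the matrix $\Xi$ is within $O_\eta(\gamma m_0)$ of $\mathbb E_s\Xi$ in operator norm.

The new noises have mean zero given $\mathcal F_s$. By Lemma 7(b) at time $s+1$,
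$$\mathbb E_s\Xi=\mathbb E_s[\mathcal B^*\zeta]=\tfrac N2(\Lambda_s)_{U'},$$
which has norm at most $\delta k$. Hence $m_0/2\le k+\delta k+O_\eta(\gamma m_0)$, and so $m_0\le4k$ for small $\gamma$. We conclude that

$$\left\|\Xi-\tfrac N2(\Lambda_s)_{U'}\right\|=O_\eta(\gamma k)\quad\text{on }\Omega_4.\tag{11}$$

*Step 4: the bounds at time $s+1$.* By Markov's inequality, $\mathbb P_{s+1}(\Omega_4^c)\le e^{-k^{1/4}}$, except with probability $e^{-k^{1/4}}$. Assume this holds and that time $s+1$ is regular.

By (3), $\theta_{s+1}\ge1-\delta$. Lemma 7(b) and (11) give $\|\Lambda_{s+1}\|\le\delta+O_\eta(\gamma)\le2\delta$. They also show that $\|\Xi-\frac N2\Lambda_{s+1}\|=O_\eta(\gamma k)$ on $\Omega_4$. Lemma 7(c) and (9) now give
$$\left\|\bar S_{s+1}-\theta_{s+1}I-\bar S_{s+1}\circ\Lambda_{s+1}\right\|\le54\sqrt\eta+O_\eta(\gamma)\le\delta/4.$$
This implies $\|\bar S_{s+1}-I\|\le4\delta$. So $\|\bar S_{s+1}\circ\Lambda_{s+1}-\Lambda_{s+1}\|\le8\delta^2\le\delta/4$, and (7) follows. ∎

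#### Counting the marked directions

Let $\nu_s$ be the law (4) without the factor $e^{-|\zeta|^2/2}$. Its density is proportional to
$$\det(S)^a\exp\left(-\tfrac N2\operatorname{tr}S-\tfrac{\rho^2}2|S|^2+\langle h_s,S\rangle\right).$$

**Lemma 10.** *At a regular time, $\|\mathbb E_{\nu_s}S-\theta_sI\|\le\delta/4$.*

*Proof.* Identity (6), with no measurements and constant $Q$, reads
$$\tfrac N2(\mathbb E_{\nu_s}S-\theta_sI)=\mathbb E_{\nu_s}[S\circ(h_s-\rho^2S)].$$
Under $\nu_s$ we can write $S=G^{\mathsf T}G$, where $G$ has density proportional to
$$\exp\left(-\tfrac N2|G|^2+\operatorname{tr}(Gh_sG^{\mathsf T})-\tfrac{\rho^2}2|G^{\mathsf T}G|^2\right).$$
This density is even. It is $(k/2)$-strongly log-concave, since $|G^{\mathsf T}G|^2$ is convex in $G$ and $\|h_s\|\le4\sqrt\eta\,k$. Lemma 8 with the operator norm gives $\mathbb E\|G\|^4\le C$. So the right side of the identity has norm at most $C\sqrt\eta\,k$, which suffices for small $\eta$. ∎

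In particular, time $0$ is good if it is regular.

**Lemma 11.** *With probability at least $0.98$, all times $0,\dots,t$ are good and $\dim U_t\ge k-R$.*

*Proof.* At a good time $s$, let $H_s=\sum\pm vv^{\mathsf T}$, summed over the marked eigenvectors with the signs of their eigenvalues. At other times let $H_s=0$. Put $r_s=|H_s|^2$, which at a good time is the number of marked directions. By (7) and Lemma 10,

$$\mathbb E_s\langle H_s,\,S_s-\mathbb E_{\nu_s}S\rangle\ge r_s\delta/4.\tag{12}$$

Let $\mathbb Q$ be the law under which $(A,Z)$ is unchanged but the answers $y_j$ are independent $\mathcal N(0,k^{10})$ variables. The measurements, the subspaces and the $H_s$ remain the same functions of the known information. Since $\mathbb E|A|^2\le2k+1$, the chain rule for relative entropy gives $\mathrm{KL}(\mathbb P\,\|\,\mathbb Q)\le5W\log k$.

Under $\mathbb Q$, the conditional law of $S_s$ is $\nu_s$, which is $\rho^2$-strongly log-concave. Moreover, $\langle H_s,S_s\rangle$ is $\mathcal F_{s+1}$-measurable, because the marked directions lie in $V_s$. So $\mathbb E_{\mathbb Q}e^\xi\le1$ for
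$$\xi=\sum_{s<t}\left(\lambda\langle H_s,\,S_s-\mathbb E_{\nu_s}S\rangle-\frac{\lambda^2r_s}{2\rho^2}\right),\qquad\lambda=\frac{\rho^2\delta}4.$$
The Donsker–Varadhan inequality gives $\mathbb E_{\mathbb P}\,\xi\le\mathrm{KL}(\mathbb P\,\|\,\mathbb Q)$. With (12), this yields
$$\frac{\rho^2\delta^2}{32}\,\mathbb E\sum_sr_s\le5W\log k.$$
For large $C_1$, therefore, $\sum_sr_s\le R/2$ with probability at least $0.99$.

On that event, Lemma 6 shows that $\dim U_{s+1}\ge k-R$ whenever times $0,\dots,s$ are good. Now apply Lemma 9 inductively. Its exceptional events, and the event that some time is irregular, have total probability $o(1)$. ∎

#### The share of the solution in each subspace

**Lemma 12.** *If time $s$ is good and $V\subseteq U_s$ is $\mathcal F_s$-measurable, then*
$$\mathbb E_s|P_Vu|^2\le\frac Na\left(1+\frac{2\dim V}a\right)\mathbb E_s[e_1^{\mathsf T}u].$$

*Proof.* Let $S=S_s$ and $\Gamma=\mathbb E_sS^{-1}$. By Lemma 7(a), $\|\Gamma\|\le N/a$.

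The matrix $S$ is the Schur complement of $A$ onto $U_s$, and $A$ is known on $U_s^\perp$. By block inversion there is an $\mathcal F_s$-measurable vector $z\in U_s$ with
$$P_{U_s}u=S^{-1}z,\qquad z^{\mathsf T}S^{-1}z\le e_1^{\mathsf T}u.$$

In direction $H$, the Hessian of minus the logarithm of (4) is at least $a|S^{-1/2}HS^{-1/2}|^2$. So the Brascamp–Lieb variance inequality [3] gives, for symmetric $M$,
$$\operatorname{Var}_s\langle M,S^{-1}\rangle\le a^{-1}\,\mathbb E_s|S^{-1/2}MS^{-1/2}|^2.$$
We use this in two ways.

- For $M\succeq0$, the right side is at most $a^{-1}\mathbb E_s\langle M,S^{-1}\rangle^2$. As $a\ge2$, we get $\mathbb E_s\langle M,S^{-1}\rangle^2\le2\langle M,\Gamma\rangle^2$.
- For $M=(vz^{\mathsf T}+zv^{\mathsf T})/2$, we get $\operatorname{Var}_s(v^{\mathsf T}S^{-1}z)\le a^{-1}\mathbb E_s[(v^{\mathsf T}S^{-1}v)(z^{\mathsf T}S^{-1}z)]$.

Sum the second bound over an orthonormal basis of $V$. Then apply Cauchy–Schwarz and the first bound:
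$$\mathbb E_s|P_Vu|^2\le|\Gamma z|^2+\frac2a\langle P_V,\Gamma\rangle\,z^{\mathsf T}\Gamma z\le\|\Gamma\|\left(1+\frac{2\dim V}a\right)z^{\mathsf T}\Gamma z.\qquad∎$$

*Proof of Theorem 3.* Let $\hat x$ be the output, and let $V_t$ be the span of $P_{U_t}\hat x$. The subspaces $V_0,\dots,V_t$ are orthogonal, and their sum contains $\hat x$. Hence

$$|\hat x-u|^2\ge|u|^2-\sum_{s\le t}|P_{V_s}u|^2.\tag{13}$$

Let $\chi_s$ be the indicator that time $s$ is good, $V_s\ne\{0\}$, and $\sum_{i\le s}\dim V_i\le R+1$. It is $\mathcal F_s$-measurable. At most $\min\{t,R\}+1$ of the $\chi_s$ equal $1$, and $\sum_s\chi_s\dim V_s\le R+1$. By Lemmas 5 and 12,
$$\mathbb E\sum_s\chi_s|P_{V_s}u|^2\le\frac{N^2}{2a^2}\left(\min\{t,R\}+1+\frac{2(R+1)}a\right)\le18T^2\left(\min\{t,R\}+1+\frac{6T(R+1)}k\right).$$
By (3), this is at most $10^{-4}T^3$ when $c$ is small enough.

By Markov's inequality and Lemma 11, the sum in (13) is at most $T^3/64$ with probability at least $0.97$. On the event of Lemma 5 we then have $|\hat x-u|\ge\frac{\sqrt3}2|u|$, and so $|\hat x-B^{-1}e_1|\ge|u|/2$. Thus, with probability at least $0.9$, the instance is valid and
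$$f(\hat x)-f^*\ge\frac1{240T^2}\cdot\frac{T^3}{64},\qquad f(0)-f^*\le\frac{5T}2.$$
For $c<10^{-5}$ this contradicts the assumed accuracy. ∎

### 4.2 Proof of Theorem 4

The next lemma is minibatch Katyusha [2], in loopless form [18], expressed in terms of partial derivatives. Appendix A gives a proof.

**Lemma 13.** *On $\mathcal Q$, relative error $\varepsilon$ can be achieved with probability $0.8$ using $O(n\sqrt\kappa\log\frac L{\mu\varepsilon})$ partial derivatives, in $O(\sqrt{L/\mu}\log\frac L{\mu\varepsilon})$ rounds. Each round queries at most two points.*

*Proof of Theorem 4.* Put $\lambda=nL_{\max}/m$ and $a_j=A^{1/2}e_j$. Draw $O(m\log n)$ independent uniform indices, and let $J$ be the set obtained. For uniform $j$, the matrix
$$(A+\lambda I)^{-1/2}\big(n\,a_ja_j^{\mathsf T}+\lambda I\big)(A+\lambda I)^{-1/2}$$
has mean $I$ and norm at most $m+1$. By the matrix Chernoff bound [27], its sample average is at least $I/2$ with probability $0.99$. In that case $z^{\mathsf T}Az\le\lambda|z|^2$ for every $z$ orthogonal to $\{a_j:j\in J\}$.

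Let $P$ be the projection onto these vectors $z$. The Schur complement of $A_{JJ}$ in $A$ is a principal block of $A^{1/2}PA^{1/2}$. So its norm is at most $\|PAP\|\le\lambda$.

Read $A_{JJ}$ in one round, using $|J|^2+|J|$ queries. Let $\tilde f$ be obtained from $f$ by minimizing over the coordinates in $J$. Its Hessian is the Schur complement. That matrix has spectrum in $[\mu,\min\{L,\lambda\}]$ and diagonal at most $L_{\max}$. Also $\tilde f(0)\le f(0)$, and the two functions have the same minimum value.

At any point, one round of $|J|$ queries determines the minimizing values of the coordinates in $J$. After that, each partial derivative of $\tilde f$ at this point is one partial derivative of $f$.

Run Lemma 13 on $\tilde f$ in this way, and complete its output by one more minimization over $J$. The number of rounds is as claimed. The extra minimizations cost $O(|J|\sqrt{n\kappa/m}\log(n/\varepsilon))$ queries, which is within the stated bound because $m\le n$. ∎

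### 4.3 Proof of Theorem 1 and Corollary 2

*Upper bound.* An algorithm with $W$ queries and $t$ rounds can be run on $q$ processors in at most $t+W/q$ rounds. We use the best of three algorithms.

- Theorem 4 with $m=1$ gives the term $\sqrt{L/\mu}$.
- Reading $A$ and $b$ in full gives the term $n^2/q$.
- Theorem 4 with $m=(q^2n\kappa)^{1/5}$ gives $m^2/q=\sqrt{n\kappa/m}=(n\kappa)^{2/5}q^{-1/5}$. If this $m$ exceeds $n$, the second algorithm is already better.

*Lower bound.* Let $\varepsilon_0=\min\{c,1/10\}$, and let $t=\mathrm{Rounds}_\varepsilon(q)$. Clearly $t\ge1$.

If $\kappa\ge1/c$, apply Theorem 3(ii) with $k=n$ and $K=\kappa$, scaling the functions by $L_{\max}$. This gives $qt=\Omega(n\sqrt\kappa/\log^2n)$. For smaller $\kappa$, take $A=\mu I$ and a standard Gaussian $b$. After $n/2$ queries, half the entries of $b$ are unseen, so for large $n$ the relative error exceeds $1/8$ with probability close to $1$. The same bound follows.

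It remains to show $t=\Omega(D/\log^2n)$. We may assume $D^2\ge4/c$. If $q\le D$, then $q\le(n\kappa)^{1/3}$. In that case $qD\le(n\kappa)^{2/3}\le n\sqrt\kappa$, and the previous bound suffices.

So suppose $q>D$, and put
$$k=\lfloor\sqrt{qD}\rfloor,\qquad K=D^2/4.$$
Then $k\le n$ and $1/c\le K\le k^2$. Let the columns of $E\in\mathbb R^{n\times k}$ be the normalized indicator vectors of $k$ disjoint sets of $\lfloor n/k\rfloor$ coordinates. For $I/K\preceq B\preceq I$, define
$$F(x)=\mu K\left(\tfrac12z^{\mathsf T}Bz-z_1\right)+\tfrac\mu2|x-Ez|^2,\qquad z=E^{\mathsf T}x.$$

The Hessian of $F$ has spectrum in $[\mu,\mu K]\subseteq[\mu,L]$. Its diagonal entries are at most
$$\frac{2\mu Kk}n+\mu\le\frac{\mu D^{5/2}q^{1/2}}{2n}+\mu\le\frac{L_{\max}}2+\mu\le L_{\max}.$$
So $F\in\mathcal Q$.

Each partial derivative of $F$ is determined by one linear measurement of $B$. If $x$ has relative error $\varepsilon$ for $F$, then $E^{\mathsf T}x$ has relative error at most $\varepsilon$ for $\frac12z^{\mathsf T}Bz-z_1$. By Theorem 3(i), either $t\ge cD/2$, or
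$$qt\ge\frac{ck^2}{\log^2k}\ge\frac{cqD}{4\log^2n}.$$
This proves Theorem 1. ∎

For Corollary 2, observe that
$$q\Phi=q+n\sqrt\kappa+\min\left\{q\sqrt{L/\mu},\ (n\kappa)^{2/5}q^{4/5},\ n^2\right\}.$$
The first entry of the minimum equals $n\sqrt\kappa$ at $q=n\sqrt{L_{\max}/L}$. The second does so at $q=n^{3/4}\kappa^{1/8}$. Since $q^*\le n$, both claims follow. ∎

## 5 Discussion

On quadratics, Theorem 1 determines the parallel query complexity of coordinate methods up to logarithmic factors. The limit found in [7] can be overcome by changing the algorithm, whereas the limit $q^*$ cannot. The proof of the lower bound is unchanged if a query may return a function value, a directional derivative, or any linear measurement of the data.

The lower bound also holds for general smooth strongly convex functions, since these include the quadratics. Our algorithm relies on a constant Hessian, and we do not determine the threshold for that larger class. We also leave open the exact logarithmic factors, including the dependence of the number of rounds on $\log(1/\varepsilon)$.

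## A Missing Proofs

**Proof of Lemma 5.** Recall that $\beta\ge C_0$ is large. For an $N\times k$ standard Gaussian matrix, the least singular value is at least $(\beta+1)/(2e\sqrt N)$, except with probability $2^{-\beta-1}$ [15, Proposition 10.4]. So $A\succeq I/(119T^2)$. With probability $1-e^{-\Omega(k)}$, also $\|A\|\le9$ and $\|B-A\|\le3k^{-7/2}$. Since $T\le k$, this gives the bounds on $B$, and $\|B^{-1}\|\,\|B-A\|=o(1)$.

Write $A=G^{\mathsf T}G$, and regress the first column of $G$ on the others. This gives $u=p^{-1}(1,-w)$, where $p$ is the squared residual and $w$ is the coefficient vector. Here $Np$ has the law $\chi^2_{\beta+1}$, and $|w|^2$ has the law of $\chi^2_{k-1}/\chi^2_{\beta+2}$ [22, Section 3.2].

Hence $\mathbb E[e_1^{\mathsf T}u]=\mathbb E\,p^{-1}=N/(\beta-1)$. With probability at least $0.97$ we have $T/2\le p^{-1}\le4T$ and $|w|^2\ge T/4$. The remaining claims follow. ∎

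**Proof of Lemma 8.** By Kirszbraun's theorem, extend $F$ to an $\ell$-Lipschitz map on the whole space. By Caffarelli's theorem [5], $F(X)$ then has the law of $\hat F(g)$, where $\hat F$ is $\ell$-Lipschitz and $g$ is a standard Gaussian vector.

Pisier's inequality [25] states that, for an independent copy $g'$,
$$\mathbb E\|\hat F(g)-\mathbb E\hat F\|_*\le\tfrac\pi2\,\mathbb E\|\partial\hat F(g)\,g'\|_*.$$
Given $g$, the vector $\partial\hat F(g)g'$ is Gaussian with covariance at most $\ell^2I$. So the right side is at most $\frac\pi2\ell\omega$.

By Gaussian concentration, $\|\hat F(g)-\mathbb E\hat F\|_*$ exceeds $\frac\pi2\ell\omega+\ell r$ with probability at most $e^{-r^2/2}$. Finally, $\|\mathbb E[F\mid\Omega]-\mathbb E\hat F\|_*\le\pi\ell\omega$, because $\Omega$ has probability at least $1/2$. ∎

**Proof of Lemma 13.** Put $\sigma=\mu/2$ and $M=(A-\sigma I)^{1/2}$. Define
$$\phi(w)=\tfrac12|Mw-b|^2,\qquad\psi(w)=\tfrac\sigma2|w|^2.$$
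The minimizer of $\phi+\psi$ is $w^*=MA^{-1}b$. Write $e(w)$ for the optimality gap of $\phi+\psi$. Then
$$\sigma\,(f(x)-f^*)\le e(Mx)\le L\,(f(x)-f^*).$$
So it suffices to reduce $e$ by a factor of $\varepsilon\sigma/L$.

Set
$$\ell=\lfloor n\sqrt{L_{\max}/L}\rfloor,\qquad p=\ell/n,\qquad L'=3L_{\max}/p^2,\qquad\tau=\sqrt{\sigma/L'}\le p/2.$$
Starting from $y=z=\tilde w=0$, repeat the following, with independent uniform indices $j_1,\dots,j_\ell$:
$$w=\tau z+\tfrac p2\tilde w+\left(1-\tau-\tfrac p2\right)y,\qquad g=\nabla\phi(\tilde w)+\frac1p\sum_{i=1}^\ell Me_{j_i}e_{j_i}^{\mathsf T}M(w-\tilde w),$$
$$z^+=\arg\min_v\left\{\langle g,v\rangle+\psi(v)+\tfrac{L'\tau}2|v-z|^2\right\},\qquad y^+=w+\tau(z^+-z).$$
With probability $p$ set $\tilde w^+=y$, and otherwise set $\tilde w^+=\tilde w$.

Every iterate has the form $Mx$, and we store only $x$. This is possible because $z^+$ is a linear combination of $z$ and $g$, and $M(Mx)-b=\nabla f(x)-\sigma x$. An iteration needs $\ell$ partial derivatives at the point representing $w$. It needs $n$ more when $\tilde w$ has changed.

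Let $\phi_w$ be the linearization of $\phi$ at $w$. The estimate $g$ is unbiased, and $L'-L\ge2L_{\max}/p^2$. Hence
$$\frac{\mathbb E|g-\nabla\phi(w)|^2}{2(L'-L)}\le\frac p4|M(w-\tilde w)|^2=\frac p2\big(\phi(\tilde w)-\phi_w(\tilde w)\big).$$
By smoothness and Young's inequality,
$$\phi(y^+)\le\phi(w)+\tau\langle g,z^+-z\rangle+\frac{L'\tau^2}2|z^+-z|^2+\frac{|g-\nabla\phi(w)|^2}{2(L'-L)}.$$

Add the bound $\psi(y^+)\le\tau\psi(z^+)+\frac p2\psi(\tilde w)+(1-\tau-\frac p2)\psi(y)$. Next compare $z^+$ with $w^*$ in the strongly convex problem that defines $z^+$. After taking expectations, use
$$\phi(w)+\tau\langle\nabla\phi(w),w^*-z\rangle=\tau\phi_w(w^*)+\tfrac p2\phi_w(\tilde w)+\left(1-\tau-\tfrac p2\right)\phi_w(y)$$
and $\phi_w\le\phi$. The result is
$$\mathbb E\left[e(y^+)+\tfrac{\sigma(1+\tau)}2|z^+-w^*|^2\right]\le\tfrac p2e(\tilde w)+\left(1-\tau-\tfrac p2\right)e(y)+\tfrac\sigma2|z-w^*|^2.$$

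It follows that the potential
$$e(y)+\left(\tfrac12+\tfrac\tau{2p}\right)e(\tilde w)+\tfrac{\sigma(1+\tau)}2|z-w^*|^2$$
shrinks in expectation by a factor of $1-\tau/2$ per iteration. It starts at no more than $4e(0)$.

Since $1/\tau=O(\sqrt{L/\mu})$, the stated number of iterations suffices. The expected number of queries per iteration is at most $2\ell$, and $\ell/\tau=O(n\sqrt\kappa)$. Markov's inequality, applied to the error and to the number of queries, completes the proof. ∎
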